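\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On uniqueness and stability of very weak solutions to equations of
$p$-Laplace type\footnote{MSC 35J92, 35A02, 35D30, 46E30}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
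\maketitle

\begin{abstract}
We determine how far below the natural exponent the Dirichlet problem for an
equation of $p$-Laplace type retains uniqueness. For every $p\neq 2$, every
dimension $N\geq 2$ and every scalar operator with standard $p$-structure,
there are two distinct solutions with the same data which belong to
$W_0^{1,r}$ for all $r<p$. This gives a negative answer to a question going
back to Iwaniec and Sbordone. More precisely, for a weight $\omega$ of
logarithmic type, solutions with $|\nabla u|^p\omega(|\nabla u|)\in L^1$ are
unique if and only if $\int_1^\infty\omega(t)^{|1/2-1/p|}\,dt/t=\infty$.
Sufficiency is proved by truncation of gradients and extends to systems and
to unbounded domains. We also show that the solution operator of the
$p$-Laplacian is uniformly continuous on bounded sets only at the natural
exponent.
\end{abstract}

\tableofcontents

\section{Introduction}

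The problem treated here originates in the articles of Iwaniec and Sbordone
\cite{IS} and of Greco, Iwaniec and Sbordone \cite{GIS}. Both are concerned
with the Dirichlet problem
\begin{equation}\label{dir}
  \Div a(x,\nabla u)=\Div f\quad\text{in }\Omega\subset\RR^N,\qquad
  u=0\quad\text{on }\partial\Omega,
\end{equation}
the model case being $a(x,\xi)=|\xi|^{p-2}\xi$. If $\Omega$ is bounded and
$f\in L^{p'}$, monotonicity provides exactly one solution in $W_0^{1,p}$. The
equation still makes sense for $u\in W_0^{1,r}$ and $f\in L^{r/(p-1)}$ with
$\max\{1,p-1\}\leq r<p$, and one then speaks of very weak solutions. For $r$
close to $p$ and regular domains, a-priori estimates \cite{IS} and existence
(see \cite{BS}) are available. To our knowledge, uniqueness in this range has
remained open for $p\neq 2$. The obstacle is that the difference of two
solutions cannot be used as a test function. For linear equations, this is
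overcome by Meyers' estimate \cite{Me}, and nonlinear systems with $p=2$ are
treated in \cite{BDS}. For $p\neq 2$, the estimate for the difference of two
solutions in \cite{GIS} contains an error term which persists even if the data
coincide. It yields uniqueness only in spaces logarithmically close to
$W^{1,p}$, the grand Sobolev spaces. In the Zygmund scale, the best result we
know of is due to Farroni, Greco and Moscariello \cite{FGM}, who obtain
uniqueness for $\nabla u\in L^p\log^{-\alpha}L$ with $0<\alpha\leq p/|p-2|$.

We show that for $p\neq2$ and $N\geq 2$, uniqueness fails in $W_0^{1,r}$ for
\emph{every} $r<p$, and we locate the point where it is lost. If $\omega$ is a
decreasing weight of logarithmic type, solutions with
$|\nabla u|^p\omega(|\nabla u|)\in L^1$ are unique if and only if
\begin{equation}\label{test}
  \int_1^\infty \omega(t)^{\left|\frac12-\frac1p\right|}\,\frac{dt}{t}=\infty
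\end{equation}
(Theorem~\ref{thm:uniq} and Theorem~\ref{thm:nonuniq}). This criterion is the
same for all scalar operators with standard $p$-structure, with merely
measurable dependence on $x$. In the Zygmund and grand Sobolev scales, it
reads $\alpha\leq 2p/|p-2|$. Thus the known range can be doubled, but cannot
be extended any further.

Our truncation lemma is a variant of one by Kr\"omer and Lilli \cite{KL}. Building on
\cite{FMP}, they use truncations of gradients which respect Dirichlet
conditions on possibly unbounded domains to separate the regular part of a
sequence from its concentrating remainder. The truncation levels are then
selected so that, in the limit, the two parts do not interact under the
nonlinear operator. Their subject is the compactness of bounded sequences in
$W^{1,p}$. We apply a similar truncation to a single function of possibly
infinite energy, the difference $w=u-v$ of two solutions. The equation bounds
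the energy of the regular part of $w$ by an interaction term on the set where
$w$ has been modified (Proposition~\ref{prop:inter}). In the absence of an
energy bound, a diagonal argument no longer finds good levels. Instead, we
average over the levels with a weight built from the integrand in
\eqref{test}, and the divergence of that integral makes the averaged
interaction negligible. Truncation of gradients by means of maximal functions
goes back at least to Acerbi and Fusco \cite{AF}. Its use for very weak
solutions, including the integration over levels, is due to Lewis \cite{Le},
and Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM} applied it to the
difference of two solutions for $p=N$.

If the integral converges, we construct a concentrating sequence for which the
interaction survives. This part relies on convex integration \cite{MS} with
the staircase laminates of Faraco \cite{Fa}, which were used by Astala, Faraco
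and Sz\'ekelyhidi \cite{AFS} to obtain very weak solutions of linear
equations. Restarting the construction on small error sets is a device also
found in \cite{KMSX}. By such methods, Colombo and Tione \cite{CT} found
nonclassical $p$-harmonic functions in $W^{1,r}$ for $r$ near
$\max\{1,p-1\}$; see also \cite{KMSX}. Examples with $f=0$ cannot exist for
$r$ near $p$, because of the regularity theorems in \cite{IS,Le}. The new
point here is that $f$ is not prescribed. Then $\nabla v$ is a free variable,
and it tunes the coefficient $(|\nabla u|+|\nabla v|)^{p-2}$ of the equation
for $w$. For $p\neq 2$, this produces an arbitrarily large contrast, which has
the same effect as the large ellipticity ratio in Serrin's linear example
\cite{Se}. We also mention that D'Onofrio and Iwaniec \cite{DI} studied the
continuity of the solution operator for $r>p$. They found that on the whole
space, uniqueness may fail in that range, due to the behavior at infinity.

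Section~\ref{sec:main} contains the assumptions, the main theorems and their
consequences in the usual scales of spaces. Uniqueness is proved in
Section~\ref{sec:uniq}, and the counterexamples are constructed in
Section~\ref{sec:nonuniq}. In Section~\ref{sec:stab} we turn to the dependence
of the solution on the data, both below and above the natural exponent. The
truncation lemma is proved in the appendix.

\subsection{Notation and preliminaries}

Throughout, $N\geq 2$, $1<p<\infty$, $p\neq 2$, $p':=p/(p-1)$ and
\[
  \theta:=\frac{2p}{|p-2|}>2,\qquad\text{so that}\qquad
  \frac1\theta=\Big|\frac12-\frac1p\Big|.
\]
Euclidean norms and the Lebesgue measure are both written as $|\cdot|$.
Integrals without a specified domain extend over $\RR^N$, and the constant $C$
may change from line to line. The centered Hardy--Littlewood maximal operator
$\cM$ satisfies
\begin{equation}\label{weak}
  |\{\cM g>\lam\}|\leq \frac{C}{\lam}\int_{\{g>\lam/2\}}g\,dx
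  \qquad\text{for $g\geq0$ and $\lam>0$,}
\end{equation}
see \cite{St}. We call a nonincreasing function
$\varphi:[0,\infty)\to(0,\infty)$ \emph{moderate} if there are constants
$K,k\geq1$ such that
\[
  \varphi(s)\leq K\big(1+\log(t/s)\big)^k\varphi(t)\qquad\text{for }0<s\leq t.
\]
Products and positive powers of moderate functions are moderate, and a
positive constant factor does not affect $K$ and $k$. Directly from the
definition, we get
\begin{equation}\label{mod}
  \int_0^t s^{b-1}\varphi(s)\,ds\leq Ct^b\varphi(t)
  \qquad\text{and}\qquad
  s^p\varphi(s)\leq C\,\frac st\,t^p\varphi(t)\quad(0\leq s\leq t)
\end{equation}
for $b,t>0$, where $C$ only depends on $K$, $k$, $b$ and $p$.

\section{A characterization of uniqueness}\label{sec:main}

Let $\Omega\subset\RR^N$ be open and nonempty, and let $M\geq1$. We consider
the operator $F(u):=\Div a(x,\nabla u)$, where
\begin{gather}
  a:\Omega\times\RR^{M\times N}\to\RR^{M\times N}
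  \text{ is a Carath\'eodory function with }a(x,0)=0,\tag{a:0}\label{a0}\\
  \big(a(x,\xi)-a(x,\zeta)\big):(\xi-\zeta)\geq
  L^{-1}(\kappa+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\tag{a:1}\label{a1}\\
  |a(x,\xi)-a(x,\zeta)|\leq L(\kappa+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|
  \tag{a:2}\label{a2}
\end{gather}
for a.e.~$x$ and all $\xi\neq\zeta$. Here, $L\geq1$ and $\kappa\in[0,1]$ are
constants, with $\kappa=0$ if $|\Omega|=\infty$. The class of solutions is
determined by a weight $\omega$ such that
\begin{gather}
  \omega:[0,\infty)\to(0,1]\text{ is continuous and nonincreasing, }
  \omega=1\text{ on }[0,1],\tag{$\omega$:0}\label{w0}\\
  \omega(t^2)\geq c_\omega\,\omega(t)\text{ for $t\geq1$, with a constant }
  c_\omega\in(0,1].\tag{$\omega$:1}\label{w1}
\end{gather}
We set $\Phi(t):=t^p\omega(t)$ and
\[
  X_\omega:=\Big\{u\in W^{1,1}_{\rm loc}(\RR^N;\RR^M)\ \Big|\
  u=0\text{ a.e.~outside }\Omega,\ \int|u|^p+\Phi(|\nabla u|)\,dx<\infty\Big\}.
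\]
The following facts will be used freely. In particular, they show that $F(u)$
is a well defined distribution on $\Omega$ for every $u\in X_\omega$.

\begin{lem}
Assume \eqref{w0} and \eqref{w1}. Then $\omega$ is moderate. Moreover,
$\Phi(s)\leq C\Phi(t)$ for $s\leq t$, $\Phi(\lam t)\leq\lam^p\Phi(t)$ for
$\lam\geq1$, and $t^r\leq C(r)\Phi(t)$ for $t\geq1$ and $r<p$.
\end{lem}
\begin{proof}
Iterating \eqref{w1} gives $\omega(t)\geq C^{-1}(1+\log t)^{-k}$ for $t\geq1$,
with a suitable $k$. Let $0<s\leq t$. If $t\leq\max\{1,s^2\}$, then
$\omega(t)\geq c_\omega\omega(s)$. Otherwise, $0<\log t\leq2\log(t/s)$, and we
combine the lower bound for $\omega(t)$ with $\omega(s)\leq1$. Hence $\omega$
is moderate. The other assertions follow from \eqref{mod}, the monotonicity of
$\omega$ and its lower bound, respectively.
\end{proof}

Uniqueness requires a mild condition on the boundary: for some $c_\Omega>0$,
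\begin{equation}
  |B_\varrho(y)\setminus\Omega|\geq c_\Omega\varrho^N\qquad
  \text{for every $y\in\partial\Omega$ and $\varrho\in(0,1]$.}
  \tag{$\Omega$}\label{dom}
\end{equation}
Bounded Lipschitz domains, exterior Lipschitz domains, half-spaces and $\RR^N$
are all admissible. The two main results are the following.

\begin{thm}[Uniqueness]\label{thm:uniq}
Let $M\geq1$, and assume \eqref{a0}--\eqref{a2}, \eqref{w0}, \eqref{w1} and
\eqref{dom}. If \eqref{test} holds, then $F$ is injective on $X_\omega$.
\end{thm}

\begin{thm}[Nonuniqueness]\label{thm:nonuniq}
Let $M=1$, and assume \eqref{a0}--\eqref{a2}, \eqref{w0} and \eqref{w1}. If
\eqref{test} fails, then for every closed cube $Q\subset\Omega$ there are
$u,v\in X_\omega$, supported in $Q$ and H\"older continuous with every
exponent less than one, such that $F(u)=F(v)$ and $u\neq v$.
\end{thm}

\begin{cor}\label{cor:scales}
Let $\Omega$ be a bounded Lipschitz domain, let $M=1$, and assume
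\eqref{a0}--\eqref{a2}.
\begin{enumerate}
\item There is an $f\in\bigcap_{1\leq s<p'}L^s(\Omega;\RR^N)$ for which
\eqref{dir} has two distinct solutions in
$\bigcap_{1\leq r<p}W_0^{1,r}(\Omega)$.
\item Let $\alpha>0$. Then $F$ is injective on the set of all
$u\in W_0^{1,1}(\Omega)$ with
$\int_\Omega|\nabla u|^p\log^{-\alpha}(e+|\nabla u|)\,dx<\infty$ if and only
if $\alpha\leq 2p/|p-2|$.
\item The same equivalence holds for the grand Sobolev space of all
$u\in W_0^{1,1}(\Omega)$ with
$\sup_{0<\eps\leq p-1}\eps^\alpha\int_\Omega|\nabla u|^{p-\eps}\,dx<\infty$.
\end{enumerate}
\end{cor}

\begin{rem}~
\begin{enumerate}
\item Adding zero components to $u$ and $v$ shows that \eqref{test} also
characterizes uniqueness for the $p$-Laplace system, for every $M$.
\item Since $\kappa>0$ is allowed on bounded domains, nonuniqueness is
unrelated to the degeneracy of the $p$-Laplacian at $\xi=0$.
\item We do not claim that $\Div f$ is a measure in our examples.
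\end{enumerate}
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:scales}]
By Sobolev's embedding, every $u\in W_0^{1,1}(\Omega)$ with
$\Phi(|\nabla u|)\in L^1$ belongs to $X_\omega$. Let
$l(t):=1+\log\max\{1,t\}$. The weight $\omega=l^{-\alpha}$ satisfies
\eqref{w0} and \eqref{w1}, and \eqref{test} holds precisely if
$\alpha\leq\theta$. This proves (ii). Taking $\alpha>\theta$ and
$f:=a(\cdot,\nabla u)$, we get (i).

Since $\eps^\alpha t^{-\eps}\leq Cl(t)^{-\alpha}$ for $t\geq1$ and
$0<\eps\leq p-1$, the class in (iii) contains the one in (ii). Hence
injectivity fails in (iii) for $\alpha>\theta$. If $\alpha\leq\theta$ and $u$
is as in (iii), the choice $\eps=2^{-k}$ gives
\[
  \int_{\{\exp(2^k)<|\nabla u|\leq\exp(2^{k+1})\}}|\nabla u|^p\,dx
  \leq C\,2^{k\theta}\qquad\text{for all large $k$.}
\]
As $\sum k^{-\theta}<\infty$, we infer that $u\in X_\omega$ for
$\omega:=[l\,(1+\log l)]^{-\theta}$. This weight satisfies \eqref{w0},
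\eqref{w1} and \eqref{test}.
\end{proof}

\section{Averaging over truncation levels}\label{sec:uniq}

In this section, the assumptions of Theorem~\ref{thm:uniq} are in force, and
$u,v\in X_\omega$ satisfy $F(u)=F(v)$. On $\Omega$, we define
\[
  w:=u-v,\qquad \sigma:=a(\cdot,\nabla u)-a(\cdot,\nabla v),\qquad
  T:=\kappa+|\nabla u|+|\nabla v|,\qquad \delta:=\frac{|\nabla w|}{T},
\]
with $\delta:=0$ where $T=0$. All four functions are extended by zero. Then
$0\leq\delta\leq1$, $\Phi(T)\in L^1$, and
\begin{equation}\label{struct}
  \sigma:\nabla w\geq L^{-1}\delta^2T^p,\qquad |\sigma|\leq L\,\delta\,T^{p-1}.
\end{equation}
Finally, let
\[
  m:=\cM(|w|+|\nabla w|).
\]
Since $\Phi(|w|+|\nabla w|)\in L^1$, the set $\{m>\lam\}$ has finite measure
for every $\lam>0$, and $m<\infty$ a.e., by \eqref{weak}.

\subsection{Auxiliary results}

The first result bounds the energy of the regular part of $w$ by its
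interaction with the remainder.

\begin{prop}\label{prop:inter}
For every $\lam>0$,
\begin{equation}\label{inter}
  \int_{\{m\leq\lam\}}\delta^2T^p\,dx\leq
  C\lam\int_{\{m>\lam\}}\delta\,T^{p-1}\,dx,
\end{equation}
where $C$ does not depend on $\lam$.
\end{prop}

We also need a maximal inequality in which the weight is evaluated at the
maximal function on both sides.

\begin{lem}\label{lem:max}
Let $\varphi$ be moderate, and let $g\geq0$ satisfy $g^p\varphi(g)\in L^1$.
Then
\[
  \int(\cM g)^p\varphi(\cM g)\,dx\leq C\int g^p\varphi(\cM g)\,dx,
\]
where $C$ only depends on $N$, $p$ and the constants $K$, $k$ of $\varphi$.
\end{lem}

\subsubsection*{Proofs of Proposition~\ref{prop:inter} and Lemma~\ref{lem:max}}

\begin{proof}[Proof of Proposition~\ref{prop:inter}]
Let $w_\lam$ be the truncation of $w$ given by Lemma~\ref{lem:trunc}. On
$\{m\leq\lam\}$ we have $|\nabla w|^p\leq\omega(\lam)^{-1}\Phi(|\nabla w|)$
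a.e., and the complement of this set has finite measure. Hence
$w_\lam\in W^{1,p}\cap W^{1,\infty}$. Moreover, $\sigma$ belongs to $L^{p'}$
on $\{T\leq1\}$ and to $L^1$ on $\{T>1\}$, so that
$|\sigma||\nabla w_\lam|\in L^1$.

As a Lipschitz function in $L^p$, $w_\lam$ tends to zero at infinity. For
$\tau>0$, the function with components
$\operatorname{sgn}(w_\lam^i)(|w_\lam^i|-\tau)_+$ is therefore Lipschitz with
compact support in $\Omega$. By mollification, it is an admissible test
function for $\Div\sigma=0$. Letting $\tau\to0$, we get
$\int\sigma:\nabla w_\lam\,dx=0$ by dominated convergence. Consequently,
\[
  \int_{\{m\leq\lam\}}\sigma:\nabla w\,dx
  =-\int_{\{m>\lam\}}\sigma:\nabla w_\lam\,dx
  \leq C\lam\int_{\{m>\lam\}}|\sigma|\,dx,
\]
and \eqref{struct} yields \eqref{inter}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
Let $\Theta(t):=t^p\varphi(t)$. Since $\varphi$ is nonincreasing,
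$\Theta(t)\leq p\int_0^ts^{p-1}\varphi(s)\,ds$. By \eqref{weak} and
\eqref{mod},
\[
  \int\Theta(\cM g)\,dx\leq C\int g\int_0^{2g}s^{p-2}\varphi(s)\,ds\,dx
  \leq C\int\Theta(g)\,dx<\infty.
\]
Let $\tau\in(0,1)$. Where $g\leq\tau\cM g$, \eqref{mod} gives
$\Theta(g)\leq C\tau\,\Theta(\cM g)$. Elsewhere,
$\varphi(g)\leq K(1+\log(1/\tau))^k\varphi(\cM g)$. If $\tau$ is small enough,
the first contribution can be absorbed on the left.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniq}}

Below, $\eps\in(0,1]$, and $C$ may depend on $u$ and $v$, but not on $\eps$.

\medskip\noindent{\bf (i) Choice of the weight.}
Let $h:=\omega^{1/\theta}$ and
\[
  \psi_0(t):=\Big(1-\eps\int_1^{\max\{1,t\}}h(s)\,\frac{ds}{s}\Big)_+,\qquad
  \psi:=\psi_0+\eps h\leq2.
\]
By \eqref{test}, $\psi_0$ vanishes for large $t$. In particular,
$\psi^\theta/\omega$ is bounded for each fixed $\eps$. For $0<s\leq t$ we have
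\[
  \psi_0(s)\leq\psi_0(t)+\eps h(s)\log(t/s).
\]
Since $h$ is moderate, so is $\psi$, with constants independent of $\eps$. We
abbreviate
\[
  \Psi:=\psi(m),\qquad \rho:=\frac{\eps h(m)}{\psi(m)}\leq1,\qquad
  d\mu:=T^p\Psi^\theta\,dx,\qquad \cE:=\int\delta^2\,d\mu.
\]
We will show that $\cE\to0$ as $\eps\to0$.

To compare the levels $m$ and $T$, let $S:=\{T\leq\max\{1,m^2\}\}$. By
\eqref{w1},
\begin{equation}\label{onS}
  T^p\omega(m)\leq C\Phi(T)\qquad\text{on }S.
\end{equation}
Outside of $S$, we have $T>1$ and $\delta T=|\nabla w|\leq m<T^{1/2}$ a.e.,
whence
\begin{equation}\label{offS}
  \delta\,T^p\leq T^{p-1}m\leq T^{p-\frac12}\leq C\Phi(T)
  \qquad\text{a.e.~on }\RR^N\setminus S.
\end{equation}
Thus $\delta^2T^p\omega(m)\in L^1$, and therefore $\cE<\infty$. Now let
$q:=\min\{p,p'\}$, so that $\frac1q=\frac12+\frac1\theta$. Since
$\rho^\theta\Psi^\theta=\eps^\theta\omega(m)$, H\"older's inequality and
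\eqref{onS} give
\begin{equation}\label{key}
  \Big(\int_S(\delta\rho)^q\,d\mu\Big)^{1/q}
  \leq\cE^{1/2}\Big(\eps^\theta\int_ST^p\omega(m)\,dx\Big)^{1/\theta}
  \leq C\eps\,\cE^{1/2}.
\end{equation}

\medskip\noindent{\bf (ii) Integration over the levels.}
For a.e.~$\lam>0$,
\[
  0\leq-(\psi_0^\theta)'(\lam)\leq
  \theta\,\eps h(\lam)\psi(\lam)^{\theta-1}\lam^{-1}.
\]
We multiply \eqref{inter} by $-(\psi_0^\theta)'(\lam)$ and integrate over
$\lam\in(0,\infty)$. Since $\psi_0$ vanishes at infinity, Fubini's theorem and
\eqref{mod} yield
\[
  \int\delta^2T^p\psi_0(m)^\theta\,dx
  \leq C\int\delta\,T^{p-1}\int_0^m\eps h\psi^{\theta-1}\,d\lam\,dx
  \leq C\int\delta\,T^{p-1}m\,\rho\,\Psi^\theta\,dx.
\]
As $\rho\Psi^\theta\leq C\eps$, the complement of $S$ contributes at most
$C\eps$ to the last integral, by \eqref{offS}. Using
$\psi^\theta\leq C(\psi_0^\theta+\eps^\theta\omega)$ and
$\delta^2T^p\omega(m)\in L^1$, we arrive at
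\begin{equation}\label{EI}
  \cE\leq C(I+\eps),\qquad\text{where }
  I:=\int_S\delta\,T^{p-1}m\,\rho\,\Psi^\theta\,dx.
\end{equation}

\medskip\noindent{\bf (iii) Estimate of the interaction.}
First let $p>2$, so that $q=p'$. Lemma~\ref{lem:max} with
$g=|w|+|\nabla w|$ and $\varphi=\psi^\theta$ gives
\[
  \int m^p\Psi^\theta\,dx\leq C\int(|w|^p+\delta^pT^p)\Psi^\theta\,dx
  \leq C(1+\cE),
\]
because $\delta^p\leq\delta^2$. By H\"older's inequality and \eqref{key},
\[
  I\leq\Big(\int_S(\delta\rho)^{p'}d\mu\Big)^{1/p'}
  \Big(\int m^p\Psi^\theta\,dx\Big)^{1/p}
  \leq C\eps\,\cE^{1/2}(1+\cE)^{1/p}.
\]
Now let $p<2$, so that $q=p$. We apply Lemma~\ref{lem:max} with
$\varphi=(\eps h)^p\psi^{\theta-p}$. This function is moderate uniformly in
$\eps$, it is bounded by $\psi^\theta$ and by $C\eps^p$, and
$\varphi(m)=\rho^p\Psi^\theta$. Using \eqref{key} on $S$ and \eqref{offS} on
its complement, we get
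\[
  \int m^p\rho^p\Psi^\theta\,dx
  \leq C\int(|w|^p+\delta^pT^p)\rho^p\Psi^\theta\,dx
  \leq C\eps^p(1+\cE^{p/2}).
\]
Since $\delta^{p'}\leq\delta^2$, it follows that
\[
  I\leq\Big(\int\delta^{p'}d\mu\Big)^{1/p'}
  \Big(\int m^p\rho^p\Psi^\theta\,dx\Big)^{1/p}
  \leq C\eps\,\cE^{1/p'}(1+\cE)^{1/2}.
\]
In both cases the exponents add up to less than one, and \eqref{EI} implies
$\cE\leq C\eps(1+\cE)$. As $\cE$ is finite, $\cE\leq2C\eps$ for small $\eps$.
Moreover, $\Psi\to1$ a.e.~as $\eps\to0$. By Fatou's lemma,
$\int\delta^2T^p\,dx=0$. Hence $\nabla w=0$ a.e.~in $\RR^N$, and $w=0$ because
$w\in L^p$. \qed

\section{Solutions generated by concentration}\label{sec:nonuniq}

From now on, $M=1$. We treat $\nabla v$, $\nabla w=\nabla(u-v)$ and the
difference $\sigma$ of the fluxes as independent unknowns, with values
\[
  z=(\xi,E,\sigma)\in Z:=(\RR^N)^3.
\]
Besides the Euclidean norm $|z|$, we use
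$\|z\|:=|\xi|+|E|+|\sigma|^{1/(p-1)}$. Let $\cA$ be the set of all
$x$-independent maps $A:\RR^N\to\RR^N$ which satisfy \eqref{a0}--\eqref{a2}.
Each of them is continuous, strictly monotone and coercive, and thus a
homeomorphism of $\RR^N$. Let
\[
  K_A:=\{(\xi,E,\sigma)\in Z\mid\sigma=A(\xi+E)-A(\xi)\}.
\]
Due to \eqref{a1} and \eqref{a2}, the points of $K_A$ with $E\neq0$ satisfy
\begin{equation}\label{KA}
  C^{-1}|\sigma|\leq(\kappa+|\xi|+|E|)^{p-2}|E|\leq C|\sigma|
  \qquad\text{and}\qquad |E||\sigma|\leq C\,E\cdot\sigma.
\end{equation}
In this section, constants never depend on the choice of $A\in\cA$.

\subsection{Auxiliary results}

\begin{defn}[Laminates and fields]
The \emph{laminates} form the smallest class of probability measures on $Z$
which contains all Dirac masses and has the following property: if $\nu'$ and
$\nu''$ are laminates whose barycenters differ in at most one of the three
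components $\xi$, $E$, $\sigma$, then $\lam\nu'+(1-\lam)\nu''$ is a laminate
for every $\lam\in[0,1]$.

Let $D\subset\RR^N$ be a bounded convex polytope with nonempty interior. A
\emph{field in $D$} is a map $(\nabla v,\nabla w,\sigma):\RR^N\to Z$ such that
$v$ and $w$ are Lipschitz, $\Div\sigma=0$ in $\RR^N$, the functions
$v,w,\sigma$ vanish outside of $D$, and the map is constant on each piece of a
finite partition of $D$ into convex polytopes. Null sets are ignored.
\end{defn}

The first lemma is the standard building block of convex integration, in a
form adapted to our setting.

\begin{lem}\label{lem:real}
Let $\nu$ be a laminate with barycenter $z$, supported in $\{|\cdot|\leq R\}$,
and let $\eps>0$. Then there is a field
$\tilde z=(\nabla v,\nabla w,\sigma)$ in $D$ with mean value zero such that
$|v|+|w|\leq\eps$, $|z+\tilde z|\leq3R$, and the image of the Lebesgue measure
on $D$ under $z+\tilde z$ differs from $|D|\nu$ by at most $\eps$ in the total
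variation norm.
\end{lem}

The next lemma is the place where $p\neq2$ is essential. It says that
oscillations of $\xi$ alone allow one of the other two components to be small.

\begin{lem}\label{lem:BU}
Let $A\in\cA$, $t\geq1$ and $|\xi|\leq t$. Suppose that either
\begin{enumerate}
\item $p>2$ and a vector $\sigma$ with $|\sigma|\leq t^{p-1}$ is given, or
\item $p<2$ and a vector $E$ with $|E|\leq t$ is given.
\end{enumerate}
Then there are a vector $E$ with $|E|\leq Ct^{2-p}|\sigma|$ in case {\rm(i)},
or a vector $\sigma$ with $|\sigma|\leq Ct^{p-2}|E|$ in case {\rm(ii)}, and
points $\xi_\pm$ with $|\xi_\pm|\leq Ct$, such that $\xi$ lies on the segment
$[\xi_-,\xi_+]$ and $(\xi_\pm,E,\sigma)\in K_A$.
\end{lem}

It leads to the following step of a staircase. The function $W$ is an upper
bound for the cost of moving a state into $K_A$.

\begin{prop}\label{prop:step}
Assume \eqref{w0} and \eqref{w1}, and suppose that \eqref{test} fails. Then
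there are a constant $c_0>0$ and a locally bounded function
$W:Z\to[0,\infty)$ such that for every $A\in\cA$, the function
\[
  W_A(z):=\begin{cases}c_0\,\Phi(|\xi|+|E|)&\text{if }z=(\xi,E,\sigma)\in K_A,\\
  W(z)&\text{otherwise,}\end{cases}
\]
has the following properties.
\begin{enumerate}
\item $W_A\leq W$ and $\Phi(\|z\|)\leq C(1+W_A(z))$ on $Z$.
\item Every $z\in Z$ is the barycenter of a laminate $\nu$ with
\[
  \nu(K_A)\geq\tfrac34\qquad\text{and}\qquad\int_Z W_A\,d\nu\leq W(z).
\]
If $z$ ranges in a bounded set, the supports of these laminates lie in a
bounded set independent of $A$.
\end{enumerate}
\end{prop}

\subsubsection*{Proofs of Lemma~\ref{lem:real}, Lemma~\ref{lem:BU} and
Proposition~\ref{prop:step}}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
For a Dirac mass, take $\tilde z=0$. Next, let
$\nu=\lam\delta_{z'}+(1-\lam)\delta_{z''}$ with $\lam\in(0,1)$, where $z'-z''$
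has exactly one nonzero component $d\in\RR^N$. If this is the first or the
second component, let $n:=d/|d|$. If it is the third, let $n$ be a unit vector
orthogonal to $d$, which exists since $N\geq2$. Let $\chi\geq0$ be the
$1$-periodic function with $\chi(0)=0$, slope $1-\lam$ on $(0,\lam)$ and slope
$-\lam$ on $(\lam,1)$, and put
\[
  \varphi_k(x):=\min\big\{k^{-1}\chi(k\,n\cdot x),\ \dist(x,\RR^N\setminus D)\big\}.
\]
This function vanishes outside of $D$ and is affine on each piece of a finite
partition of $D$ into convex polytopes. Moreover, $|\nabla\varphi_k|\leq1$ and
$\varphi_k\to0$ uniformly. The subsets of $D$ where $\nabla\varphi_k$ equals
$(1-\lam)n$ and $-\lam n$ have measures converging to $\lam|D|$ and
$(1-\lam)|D|$, respectively. According to the three cases, we set
\[
  v:=|d|\varphi_k,\qquad w:=|d|\varphi_k\qquad\text{or}\qquad
  \sigma:=(n\cdot\nabla\varphi_k)\,d-(d\cdot\nabla\varphi_k)\,n,
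\]
the other two functions being zero. This defines a field $\tilde z$ with mean
value zero and $|\tilde z|\leq|d|\leq2R$, and $z+\tilde z$ equals $z'$ and
$z''$ on the two subsets above. For large $k$, it has the asserted properties.

In general, write $\nu=\lam\nu'+(1-\lam)\nu''$ and apply this construction to
the barycenters $z'$ and $z''$, which also lie in $\{|\cdot|\leq R\}$. Then
proceed by induction, with $\nu'$ and $\nu''$, on the finitely many pieces
where the values $z'$ and $z''$ are taken. (If $z'=z''$, simply cut $D$ by a
hyperplane in the right proportion.)
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:BU}]
Let $V$ denote the given vector. If $V=0$, we take $E=\sigma=0$ and
$\xi_\pm=\xi$. Otherwise, define the continuous map
\[
  G(\zeta):=\begin{cases}A^{-1}(A(\zeta)+V)-\zeta&\text{in case (i)},\\
  A(\zeta+V)-A(\zeta)&\text{in case (ii)}.\end{cases}
\]
Then $(\zeta,G(\zeta),V)\in K_A$ in case (i), and
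$(\zeta,V,G(\zeta))\in K_A$ in case (ii). In both cases, the second component
is bounded by $Ct$; in case (i), this is due to \eqref{KA}. Hence \eqref{KA}
implies that for $|\zeta|\geq t$,
\begin{equation}\label{G}
  C^{-1}|\zeta|^{-|p-2|}|V|^2\leq G(\zeta)\cdot V\leq|G(\zeta)||V|
  \leq C|\zeta|^{-|p-2|}|V|^2.
\end{equation}
Let $\ell>1$. For a unit vector $n$ and $\tau\in[-1,1]$, set
\[
  \xi_\pm:=\xi\pm2t\,\ell^{1\pm\tau}n,\qquad H(n,\tau):=G(\xi_+)-G(\xi_-).
\]
We have $t\ell^{1\pm\tau}\leq|\xi_\pm|\leq3t\ell^{1\pm\tau}$ and
$H(-n,-\tau)=-H(n,\tau)$. By \eqref{G}, we can fix $\ell$, depending only on
$p$ and the constant there, such that $H(n,1)\cdot V<0$ for every $n$. Now
extend $H$ to the two lids of the cylinder
$\overline{B_1(0)}\times[-1,1]\subset\RR^{N+1}$ by
\[
  H(\varrho n,\pm1):=\varrho H(n,\pm1)\mp(1-\varrho)V,\qquad0\leq\varrho\leq1.
\]
The result is an odd continuous map from the boundary of the cylinder into
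$\RR^N$. By the Borsuk--Ulam theorem, it has a zero. There is none on the
lids, where $H\cdot V\neq0$. Hence $G(\xi_+)=G(\xi_-)$ for some $(n,\tau)$. By
\eqref{G}, this common value is the required vector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
{\bf (i) The scales.}
Fix $\Lambda$ with $c_\omega\min\{\Lambda,\Lambda^{p-1}\}\geq4$. For $j\geq1$,
let $t_j:=\Lambda^j$, $\omega_j:=\omega(t_j)$ and
$\eta_j:=\omega_j^{1/\theta}$. Since $\omega$ is nonincreasing and
\eqref{test} fails, $\sum_j\eta_j<\infty$. We define
\[
  s_j:=t_j\,\omega_j^{\frac1p},\qquad
  e_j:=t_j\,\omega_j^{\min\{\frac1p,\frac12\}},\qquad
  b_j:=t_j^{p-1}\omega_j^{\min\{\frac1{p'},\frac12\}}.
\]
As $c_\omega\omega_j\leq\omega_{j+1}\leq\omega_j$, each of these three
sequences grows at least by the factor $4$ in every step, and
$e_{j+1}\leq\Lambda e_j$. Hence the sets
\[
  Z_j:=\{(\xi,E,\sigma)\mid|\xi|\leq s_j,\ |E|\leq e_j,\ |\sigma|\leq b_j\}
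\]
increase and eventually contain any given bounded set. Comparing exponents, we
find that $\Phi(t_j)=\eta_je_jb_j$ and
\begin{equation}\label{scales}
\begin{aligned}
  &e_j=s_j,&&t_j^{2-p}b_j=\eta_je_j,&&s_j^{p-1}=\eta_jb_j&&\text{if }p>2,\\
  &b_j=s_j^{p-1},\quad&&s_j=\eta_je_j,&&t_j^{p-2}e_j=\eta_jb_j\quad&&\text{if }p<2.
\end{aligned}
\end{equation}

\medskip\noindent{\bf (ii) Terminal states.}
Call a point \emph{$j$-terminal} if it is the barycenter of a laminate
supported in $K_A\cap\{|\xi|+|E|\leq C_1t_j\}$. We claim that $C_1\geq2$ can be
chosen independently of $j$ and $A$ such that the following holds whenever
$s_j\geq1$ and $|\xi|\leq s_j$:
\begin{itemize}
\item[(a)] If $|\sigma|\leq b_j$, then $(\xi,E',\sigma)$ is $j$-terminal for
some $E'$ with $|E'|\leq C_1\eta_je_j$.
\item[(b)] If $|E|\leq e_{j+1}$, then $(\xi,E,\sigma')$ is $j$-terminal for
some $\sigma'$ with $|\sigma'|\leq C_1\eta_jb_j$.
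\end{itemize}
Let $p>2$. Then (a) follows from Lemma~\ref{lem:BU} with $t=t_j$ and
\eqref{scales}. For (b), take $\sigma':=A(\xi+E)-A(\xi)$, which satisfies
$|\sigma'|\leq Cs_j^{p-1}=C\eta_jb_j$ by \eqref{KA}. Now let $p<2$. Then (b)
follows from Lemma~\ref{lem:BU} with $t=t_{j+1}$ and \eqref{scales}. For (a),
take $E':=A^{-1}(A(\xi)+\sigma)-\xi$. If $|E'|\geq s_j$, \eqref{KA} gives
$|E'|^{p-1}\leq Cb_j=Cs_j^{p-1}$. Thus $|E'|\leq Cs_j=C\eta_je_j$ in any case,
which proves the claim.

\medskip\noindent{\bf (iii) The cost.}
Let
\[
  \pi_j:=\prod_{i\geq j}(1+C_1\eta_i)^3,\qquad W_j:=\pi_je_jb_j,
\]
and fix $j_0$ with $s_{j_0}\geq1$ and $\pi_{j_0}\leq2$. For $j\geq j_0$, the
sequence $W_j$ increases. We set $W(z):=W_j$, where $j\geq j_0$ is the least
index with $z\in Z_j$. Choose $c_0>0$ such that $c_0\Phi(s)\leq\Phi(t)$
whenever $s\leq C_1t$. On $Z_j$, we have $|\xi|+|E|\leq2t_j$ and
$\|z\|\leq3t_j$. Since $\Phi(t_j)\leq W_j$, this shows that $W_A\leq W$ and
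$\Phi(\|z\|)\leq CW(z)$. On $K_A$, \eqref{KA} gives
$\|z\|\leq C(1+|\xi|+|E|)$. The first assertion of the proposition follows.

\medskip\noindent{\bf (iv) The splitting.}
Let $z=(\xi,E,\sigma)$, and let $j\geq j_0$ be the least index with
$z\in Z_j$. The numbers
\[
  \lam_1:=(1+C_1\eta_j)\frac{e_j}{e_{j+1}},\qquad
  \lam_2:=(1+C_1\eta_j)\frac{b_j}{b_{j+1}}
\]
lie in $(0,\frac12]$. With $E'$ from (a), define $\tilde E$ by
$E=(1-\lam_1)E'+\lam_1\tilde E$. Then $|\tilde E|\leq e_{j+1}$. With $\sigma'$
from (b), applied to $\tilde E$, define $\tilde\sigma$ by
$\sigma=(1-\lam_2)\sigma'+\lam_2\tilde\sigma$. Then
$|\tilde\sigma|\leq b_{j+1}$, so that
$\tilde z:=(\xi,\tilde E,\tilde\sigma)\in Z_{j+1}$. The measure
\[
  (1-\lam_1)\,\delta_{(\xi,E',\sigma)}
  +\lam_1(1-\lam_2)\,\delta_{(\xi,\tilde E,\sigma')}
  +\lam_1\lam_2\,\delta_{\tilde z}
\]
is a laminate with barycenter $z$. Its first two atoms are $j$-terminal, and
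we obtain $\nu$ by replacing them with the corresponding laminates. Then
$\nu(K_A)\geq1-\lam_1\lam_2\geq\frac34$, $\|\cdot\|\leq Ct_j$ on the support
of $\nu$, and
\[
  \int_Z W_A\,d\nu\leq\Phi(t_j)+\lam_1\lam_2W_{j+1}
  =e_jb_j\big(\eta_j+(1+C_1\eta_j)^2\pi_{j+1}\big)\leq W_j=W(z).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonuniq}}

{\bf (i) Freezing the coefficients.}
We first fix bounds for all stages of the construction. Let $R_1:=1$. Given
$R_n$, choose $R_{n+1}\geq3(R_n+1)$ so large that for every $A\in\cA$, the
ball $\{|\cdot|\leq R_{n+1}/3\}$ contains the supports of the laminates of
Proposition~\ref{prop:step} for all $|z|\leq R_n$, as well as all points of
$K_A$ with $|\xi|,|E|\leq R_n$. Let
\[
  \Gamma_n:=1+\sup_{|z|\leq R_{n+1}}W(z),\qquad\eps_n:=2^{-n}\Gamma_n^{-1}.
\]
The map $x\mapsto a(x,\cdot)$ is bounded and measurable from $Q$ into the
separable Banach space of continuous functions on $\{|\zeta|\leq2R_n\}$. It is
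therefore the limit in $L^1$ of its averages over the dyadic subcubes of $Q$.
Averaging in $x$ preserves \eqref{a0}--\eqref{a2}. Hence there are maps
$A_n:Q\to\cA$, constant on each cube of a finite partition, such that
\begin{equation}\label{freeze}
  \int_Q\ \sup_{|\zeta|\leq2R_n}|a(x,\zeta)-A_n(x)(\zeta)|\,dx\leq\eps_n.
\end{equation}

\medskip\noindent{\bf (ii) The iteration.}
We construct fields $z_n=(\nabla v_n,\nabla w_n,\sigma_n)$ in $Q$ with
$|z_n|\leq R_n$, and successively finer finite partitions $\cP_n$ of $Q$ into
convex polytopes on which $z_n$ is constant. We keep track of
\[
  \Delta_n:=\{x\in Q\mid z_n(x)\notin K_{A_n(x)}\}\qquad\text{and}\qquad
  I_n:=\int_QW_{A_n(x)}(z_n(x))\,dx.
\]
Start with $v_1:=0$, $w_1:=\dist(\cdot,\RR^N\setminus Q)$ and $\sigma_1:=0$.
Given $z_n$, refine $\cP_n$ so that $A_n$ and $A_{n+1}$ are also constant on
each piece. Let $D$ be such a piece, and let $z=(\xi,E,\sigma)$ and $A$ be the
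values of $z_n$ and $A_{n+1}$ on $D$. We choose a laminate $\nu_D$ with
barycenter $z$ as follows.

If $D\subset\Delta_n$, let $\nu_D$ be the laminate of
Proposition~\ref{prop:step} for $z$ and $A$. Then
$\nu_D(Z\setminus K_A)\leq\frac14$ and
$\int_Z W_A\,d\nu_D\leq W(z)=W_{A_n}(z)$.

Otherwise, $z\in K_{A_n}$, and only the change of the operator has to be
corrected. Let $d:=\sigma-A(\xi+E)+A(\xi)$. We take $\nu_D:=\delta_z$ if
$d=0$, and
\[
  \nu_D:=\frac1{1+|d|}\,\delta_{(\xi,E,\sigma-d)}
  +\frac{|d|}{1+|d|}\,\delta_{(\xi,E,\sigma+d/|d|)}
\]
if $d\neq0$. The first atom lies in $K_A$ and has the same components $\xi$
and $E$ as $z$. Thus $\nu_D(Z\setminus K_A)\leq|d|$ and
$\int_Z W_A\,d\nu_D\leq W_{A_n}(z)+\Gamma_n|d|$. By \eqref{freeze}, the sum of
$|D||d|$ over all pieces of this second kind is at most
$2(\eps_n+\eps_{n+1})\leq4\eps_n$.

On each piece $D$, we now add to $z_n$ the field provided by
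Lemma~\ref{lem:real} for $\nu_D$. This defines $z_{n+1}$ and $\cP_{n+1}$, and
$|z_{n+1}|\leq R_{n+1}$. We choose the errors in the lemma so small that they
add up to at most $\eps_n$, and that
\begin{equation}\label{unif}
  |v_{n+1}-v_n|+|w_{n+1}-w_n|\leq(2^nR_{n+1})^{-n}.
\end{equation}
Summing over the pieces gives
\[
  |\Delta_{n+1}|\leq\tfrac14|\Delta_n|+5\eps_n,\qquad
  I_{n+1}\leq I_n+5\eps_n\Gamma_n=I_n+5\cdot2^{-n}.
\]
Consequently, $|\Delta_n|\to0$ and $\sup_nI_n<\infty$.

\medskip\noindent{\bf (iii) Passage to the limit.}
By Proposition~\ref{prop:step}\,(i), $\Phi(\|z_n\|)$ is bounded in $L^1(Q)$.
Since $p>\max\{1,p-1\}$, it follows that $(z_n)$ is bounded in $L^s(Q;Z)$ for
some $s>1$. Moreover, $z_{n+1}-z_n$ has mean value zero on every piece of
$\cP_n$, which means that $(z_n)$ is a martingale. By the martingale
convergence theorem, it converges a.e.~and in $L^s$.

The differences in \eqref{unif} have Lipschitz constants at most $2R_{n+1}$.
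By interpolation, for every $\beta\in(0,1)$ their norms in $C^{0,\beta}$ are
at most $C2^{-n}$ as soon as $n(1-\beta)\geq1$. Hence $v_n\to v$ and
$w_n\to w$ in $C^{0,\beta}$, and the limit of $z_n$ has the form
$(\nabla v,\nabla w,\sigma)$, with $\Div\sigma=0$. All of these functions
vanish outside of $Q$. By Fatou's lemma, $v$ and $u:=v+w$ belong to
$X_\omega$.

Due to \eqref{freeze},
\[
  \int_{Q\setminus\Delta_n}
  |\sigma_n-a(x,\nabla v_n+\nabla w_n)+a(x,\nabla v_n)|\,dx\leq2\eps_n.
\]
As $|\Delta_n|\to0$, the integrand tends to zero in measure on $Q$. Thus
$\sigma=a(\cdot,\nabla u)-a(\cdot,\nabla v)$ a.e.~in $\Omega$, and
$F(u)=F(v)$. Finally, $\nabla w$ and $\nabla w_1$ have the same mean value on
each piece of $\cP_1$. This value is not zero, whence $u\neq v$. \qed

\section{Dependence on the data}\label{sec:stab}

Let $\Omega$ be bounded and $M=1$. For $f\in L^\infty(\Omega;\RR^N)$, let
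$\cH f:=\nabla u$, where $u$ is the unique solution of \eqref{dir} in
$W_0^{1,p}(\Omega)$. For the $p$-Laplacian, $\cH$ is the $p$-harmonic
transform of \cite{DI}. Testing with the difference of two solutions shows
that $\cH$ is uniformly continuous on bounded sets with respect to the norms
of $L^{p'}$ and $L^p$. For the $p$-Laplacian, no other exponent has this
property.

\begin{thm}\label{thm:stab}
Assume \eqref{a0}--\eqref{a2}, let $\max\{1,p-1\}\leq r<\infty$ and
$s:=r/(p-1)$.
\begin{enumerate}
\item If $r<p$, there are sequences $f_n,g_n\in L^\infty$ with the same limit
in $L^s$ such that $\cH f_n$ and $\cH g_n$ converge to different limits in
$L^r$. In particular, $\cH$ has no continuous extension $L^s\to L^r$.
\item If $r>p$ and $a(x,\xi)=|\xi|^{p-2}\xi$, there are sequences
$f_n,g_n\in L^\infty$, bounded in $L^s$, such that
$\|f_n-g_n\|_{L^s}\to0$ and $\|\cH f_n-\cH g_n\|_{L^r}=1$.
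\end{enumerate}
\end{thm}

\begin{rem}
By (i), uniqueness for $r<p$ cannot be restored by admitting only those
solutions which are limits of solutions with regular data.
\end{rem}

\subsubsection*{Proof of Theorem~\ref{thm:stab}}

{\bf (i)} Take $u$ and $v$ from Theorem~\ref{thm:nonuniq}, for any admissible
weight violating \eqref{test}, and let
$\sigma:=a(\cdot,\nabla u)-a(\cdot,\nabla v)$. These functions have compact
support in $\Omega$. Let $u_n$, $v_n$ and $\sigma_n$ be their mollifications,
and put
\[
  f_n:=a(\cdot,\nabla u_n),\qquad g_n:=a(\cdot,\nabla v_n)+\sigma_n.
\]
Since $\Div\sigma_n=0$, we have $\cH f_n=\nabla u_n\to\nabla u$ and
$\cH g_n=\nabla v_n\to\nabla v$ in $L^r$. By continuity of the Nemytskii
operator, both $f_n$ and $g_n$ converge to $a(\cdot,\nabla u)$ in $L^s$.

\medskip\noindent{\bf (ii)} Fix a unit vector $\mathbf e$, and write
$\langle x,y\rangle:=(0,x\mathbf e,y\mathbf e)\in Z$ for $x,y\in\RR$. The
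function $\tau\mapsto(1+\tau)^{p-1}-\tau^{p-1}$ maps $(0,\infty)$ onto $J$,
where $J:=(1,\infty)$ if $p>2$ and $J:=(0,1)$ if $p<2$. If $x>0$ and
$y/x^{p-1}\in J$ is the image of $\tau$, then
\begin{equation}\label{two}
  (\tau x\mathbf e,\,x\mathbf e,\,y\mathbf e)\in K_a\qquad\text{and}\qquad
  (-(1+\tau)x\mathbf e,\,x\mathbf e,\,y\mathbf e)\in K_a,
\end{equation}
and $\langle x,y\rangle$ is the barycenter of a laminate supported on these
two points. For $\eta\in(0,1)$, let
\[
  \lam_1:=\frac{1-\eta}{2-\eta},\qquad\lam_2:=\frac{1-\eta}{2^{p-1}-\eta},
  \qquad\varrho:=2^r\lam_1\lam_2.
\]
Since $\varrho\to2^{r-p}$ as $\eta\to0$, we can fix $\eta$ with $\varrho>1$.
Then choose $k>0$ such that $k$, $k\eta^{1-p}$ and $k\eta2^{1-p}$ belong to
$J$, and set $x_j:=2^j$ and $y_j:=k2^{j(p-1)}$. The measure
\[
  (1-\lam_1)\,\delta_{\langle\eta x_j,y_j\rangle}
  +\lam_1(1-\lam_2)\,\delta_{\langle x_{j+1},\eta y_j\rangle}
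  +\lam_1\lam_2\,\delta_{\langle x_{j+1},y_{j+1}\rangle}
\]
is a laminate with barycenter $\langle x_j,y_j\rangle$. We use it successively
for $j=0,\ldots,n-1$, and then split all atoms according to \eqref{two}. Only
three values of $\tau$ occur. The result is a laminate $\nu_n$ with barycenter
$\langle1,k\rangle$, supported in $K_a$, such that
\[
  \varrho^n\leq\int_Z|E|^r\,d\nu_n\leq\int_Z\|z\|^r\,d\nu_n
  \leq C\sum_{j=0}^n\varrho^j\leq C\varrho^n.
\]
The laminate
$\frac12\delta_{\langle-1,0\rangle}+\frac14\delta_{\langle1,-k\rangle}
+\frac14\nu_n$ has barycenter zero. Lemma~\ref{lem:real} yields a
corresponding field $(\nabla v_n,\nabla w_n,\sigma_n)$ in a fixed closed cube
in $\Omega$. Let
\[
  f_n:=a(\nabla v_n+\nabla w_n),\qquad g_n:=a(\nabla v_n)+\sigma_n.
\]
Then $\cH f_n-\cH g_n=\nabla w_n$, and $f_n=g_n$ wherever the field lies in
$K_a$. If the error in the lemma is small enough, depending on $n$, we obtain
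\[
  \|f_n-g_n\|_{L^s}\leq C,\qquad
  \|f_n\|_{L^s}^s+\|g_n\|_{L^s}^s\leq C\varrho^n,\qquad
  \|\nabla w_n\|_{L^r}^r\geq C^{-1}\varrho^n.
\]
Since $\cH(t^{p-1}f)=t\cH f$ for $t>0$, it remains to divide $f_n$ and $g_n$
by $\|\nabla w_n\|_{L^r}^{p-1}$. \qed

\appendix
\section{Truncation of gradients with Dirichlet conditions}

The lemma below is a variant of the truncation theorem in the appendix of
\cite{KL}; see also \cite{AF,DHM}. As in \cite{KL}, the maximal function
includes $|w|$, so that no assumption on the shape of $\Omega$ at large scales
is needed. We give the proof because we require that $w$ is left unchanged on
the whole sublevel set of the maximal function.

\begin{lem}\label{lem:trunc}
Assume \eqref{dom}, let $w\in W^{1,1}_{\rm loc}(\RR^N;\RR^M)$ vanish
a.e.~outside of $\Omega$, and let $m:=\cM(|w|+|\nabla w|)$. For every
$\lam>0$, there is a Lipschitz function $w_\lam:\RR^N\to\RR^M$ which vanishes
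on $\RR^N\setminus\Omega$, such that
\[
  |w_\lam|+|\nabla w_\lam|\leq C\lam\ \text{ a.e.},\qquad
  w_\lam=w\ \text{ and }\ \nabla w_\lam=\nabla w\ \text{ a.e.~on }\{m\leq\lam\}.
\]
Here, $C$ only depends on $N$, $M$ and $c_\Omega$.
\end{lem}
\begin{proof}
Let $w_{x,\varrho}$ denote the mean value of $w$ on $B_\varrho(x)$. Summing
Poincar\'e's inequality over dyadic radii gives the standard estimates
\[
  |w(x)-w_{x,\varrho}|\leq C\varrho\,m(x),\qquad
  |w(x)-w(y)|\leq C|x-y|\,(m(x)+m(y))
\]
for all Lebesgue points $x,y$ of $w$, cf.~\cite[Section 6.6.3]{EG}. Let $G$ be
the set of Lebesgue points $x\in\Omega$ with $m(x)\leq\lam$. On $G$, the
function $w$ is bounded by $\lam$ and Lipschitz with constant $C\lam$.

If $\Omega\neq\RR^N$, let $x\in G$ and $d:=\dist(x,\RR^N\setminus\Omega)$. We
claim that $|w(x)|\leq C\lam d$. This is clear for $d>1$. For $d\leq1$,
\eqref{dom} shows that $w$ vanishes on a subset of $B_{2d}(x)$ of measure at
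least $c_\Omega d^N$. Hence, by Poincar\'e's inequality,
\[
  c_\Omega d^N|w_{x,2d}|\leq\int_{B_{2d}(x)}|w-w_{x,2d}|\,dy\leq Cd^{N+1}\lam,
\]
and the claim follows from the first estimate above.

Consequently, the function which equals $w$ on $G$ and zero on
$\RR^N\setminus\Omega$ is Lipschitz with constant $C\lam$. We obtain $w_\lam$
by extending each component to $\RR^N$ with the same Lipschitz constant and
cutting it off at $\pm\lam$. The gradients of $w$ and $w_\lam$ agree a.e.~on
the set where the two functions agree.
\end{proof}

\end{document}
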